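\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\D{\mathcal D}
\def\p{\partial}
\def\ddb{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Stability of the K\"ahler-Ricci flow near a K\"ahler-Einstein metric without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sun and Wang proved that the K\"ahler-Ricci flow on a Fano manifold converges polynomially fast if the initial K\"ahler structure is $C^{k+10,\gamma}$ close to a K\"ahler-Einstein one. We show that closeness in the intrinsic flat distance suffices, as does an approximate lower bound on distances, provided the volume is not larger. Nothing is assumed about the curvature, the complex structure or the diffeomorphism type of the initial Fano manifold. The convergence has the uniform rate $t^{-1/2}$, which is optimal. Gromov-Hausdorff closeness with equal volume does not suffice in any complex dimension $n\geq2$. The main tool is a compactness argument for holomorphic sections which needs no curvature bound.
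\end{abstract}

\section{Introduction}
Our goal is the following stability theorem. It compares the initial metric with a K\"ahler-Einstein metric only through distances and volume. All manifolds are connected.

\begin{thm}\label{main}
Let $(M,g)$ be a compact K\"ahler-Einstein manifold of complex dimension $n$ with $Ric(g)=g$. For every $l\geq3$ and $\delta>0$ there are $\epsilon>0$ and $C>0$ with the following property. Let $(M',\omega',J',g')$ be a compact K\"ahler manifold of dimension $n$ with $\omega'\in2\pi c_1(M')$ and $c_1(M')^n\leq c_1(M)^n$. Assume one of the following:
\begin{itemize}
\item[(a)] there is a continuous map $P:M'\to M$ of nonzero degree such that $d_g(Px,Py)\leq d_{g'}(x,y)+\epsilon$ for all $x,y$;
\item[(b)] the intrinsic flat distance from $(M',g')$ to $(M,g)$ is at most $\epsilon$.
\end{itemize}
Let $g(t)$, with K\"ahler form $\omega(t)$, solve
\begin{equation}\label{KRF}
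\frac{\p g(t)}{\p t}=-Ric(g(t))+g(t),\qquad g(0)=g'.
\end{equation}
Then there are a smooth family of diffeomorphisms $f_t:M\to M'$, $t\geq1$, and a K\"ahler-Einstein structure $(\omega_\infty,J_\infty,g_\infty)$ on $M$, such that $f_t^*\omega(t)=\omega_\infty$, $\|f_t^*g(t)-g\|_{C^l}\leq\delta$ and
\begin{equation}\label{rate}
\|f_t^*g(t)-g_\infty\|_{C^l}+\|f_t^*J'-J_\infty\|_{C^l}\leq C\,t^{-1/2}\qquad(t\geq1).
\end{equation}
If $(M',J')$ has no K\"ahler-Einstein metric, then no choice of diffeomorphisms gives a rate $t^{-\alpha}$ with $\alpha>1/2$.
\end{thm}

The last case occurs for Tian's deformations of the Mukai-Umemura threefold (\cite{Ti}, \cite{Do3}). The natural next step would be to replace (a) and (b) by Gromov-Hausdorff closeness. This is impossible.

\begin{thm}\label{GH}
Let $n\geq2$, let $M=(\PP^1)^n$ with its K\"ahler-Einstein metric $g$, and let $M'=\mathbb F_1\times(\PP^1)^{n-2}$, where $\mathbb F_1$ is the blow-up of $\PP^2$ at a point. There are K\"ahler metrics in $2\pi c_1(M')$ which have the same volume as $g$ and converge to $(M,g)$ in the Gromov-Hausdorff sense. None of the flows starting from them converges smoothly, modulo diffeomorphisms, to a K\"ahler-Einstein metric.
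\end{thm}

\begin{rmk}
Theorem \ref{main} strengthens the main theorem of Sun-Wang \cite{SW}. There $M'=M$, the three tensors $\omega',J',g'$ are $C^{k+10,\gamma}$ close to a K\"ahler-Einstein structure, and the exponent is not determined. In that setting the Chern numbers agree and the identity map satisfies (a). Our hypotheses allow arbitrarily large diameter and arbitrarily negative scalar curvature, and it is part of the conclusion that $M'$ is diffeomorphic to $M$. The condition $\omega'\in2\pi c_1(M')$ is essential: a round sphere with a tiny handle, rescaled to area $4\pi$, satisfies (a).
\end{rmk}

By Cao \cite{Cao}, the flow (\ref{KRF}) exists for all time. In general it converges to a possibly singular soliton (\cite{CW}, \cite{CSW}). Sun and Wang derived their theorem from a {\L}ojasiewicz inequality for Perelman's entropy \cite{Pe}, following the work of Chen-Sun \cite{CS} on the Calabi flow. Tian-Zhang-Zhu \cite{TZZ} treat solitons and arbitrary initial metrics, on manifolds already known to be small deformations of the given one. For a fixed complex structure, the flow is known to regularize very rough potentials (\cite{ST}, \cite{GZ}, \cite{DL}). The Riemannian theory of rough initial data \cite{KL} needs $C^0$ closeness of the metric tensors. The passage from metric to algebraic convergence is due to Donaldson-Sun \cite{DS} and Liu-Sz\'ekelyhidi \cite{LS}, under bounds on the Ricci curvature. The main new point here is that, for Fano manifolds with a smooth limit, this passage can be made with no curvature bound.

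The intrinsic flat distance was introduced by Sormani-Wenger \cite{SoW}, and (a) is a coarse form of the ``volume above, distance below'' condition of Allen-Perales-Sormani \cite{APS}. The exponent $1/2$ is the one suggested by Neeman's inequality for moment maps \cite{Ne}. It is consistent with the logarithmic asymptotics which Lam \cite{Lam} recently proved for the potentials of an individual flow.

The proof runs as follows. Consider a sequence $M_i$ with $\epsilon\to0$. We first construct Lipschitz maps to $M$ which are almost isometric outside sets of small volume. We have no control of the geometry on these sets. However, the energy of a projective embedding of $M_i$ is a topological number, so the embeddings converge weakly to a rational map on $M$. A loss of energy would leave too few holomorphic sections on $M$, because the first two terms of the Hilbert polynomial of a Fano manifold depend only on its volume. Hence the convergence is strong. This lets us transplant sections from $M$ to $M_i$, and shows that $M_i\to M$ in a Hilbert scheme, with potentials converging in $L^1$. The flow turns this into smooth convergence at positive times. From then on a {\L}ojasiewicz inequality with exponent $3/4$ controls it.

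Section 2 sets up the comparison between $M_i$ and $M$. Section 3 proves the convergence of the complex structures and of the flows. Section 4 proves the sharp rate, and Section 5 completes the proofs of the two theorems.

\section{Preliminaries}
We write $m=2n$ and $V=\Vol(M,g)$. The symbol $\|\cdot\|$ denotes the $L^2$ norm, and $\Delta=2\tr_\omega\ddb$ is the Riemannian Laplacian. In Sections 2 and 3, $(M_i,\omega_i,J_i,g_i)$ is a sequence satisfying the hypotheses of Theorem \ref{main} with $\epsilon_i\to0$. In particular $\Vol(M_i)\leq V$. We pass to subsequences without comment.

In case (b) we use only the following facts (\cite[Theorem 4.2]{SoW}, \cite{AK}). The $M_i$ and $M$ have distance preserving embeddings in one complete metric space, in which $M_i\to M$ weakly as currents. That is, the integrals of $u_0\,du_1\wedge\dots\wedge du_m$ converge for bounded Lipschitz functions $u_j$. Moreover $\liminf\Vol(M_i\cap O)\geq\Vol(M\cap O)$ for every open set $O$.

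The first lemma is in the spirit of \cite{BI} and \cite{Por}. Here $|dF|$ is the Hilbert-Schmidt norm.

\begin{lem}\label{maps}
For a suitable orientation of $M$ there are open sets $U_i\subset M_i$, Lipschitz maps $F_i:U_i\to M$, and Lipschitz functions $\chi_i:M_i\to[0,1]$ supported in $U_i$, such that
\begin{equation}\label{Fi}
\|dF_i\|_{L^\infty}^2\leq m+o(1),\qquad \|d\chi_i\|\to0,\qquad \int\chi_iF_i^*dV_g\to V.
\end{equation}
\end{lem}
\begin{proof}
Let $Z$ be a metric space and $P:Z\to M$ any map with $d_g(Px,Py)\leq d(x,y)+r^2$, where $r$ is small. Embed $M$ isometrically in Euclidean space, with coordinates $x_a$, so that $\sum|dx_a|^2=m$. Let $\{p_j\}\subset M$ be a maximal $r$-separated set, $B_j=B(p_j,4r)$, and $\ell_{aj}=\sup_{B_j}|dx_a|$. Omitting the $j$ for which $P^{-1}B_j$ is empty, put
$$H_{aj}(z)=\inf_{y\in P^{-1}B_j}\big(x_a(Py)+\ell_{aj}d(z,y)\big),\qquad \rho_j(z)=\inf_{y\in Z}\big(d_g(p_j,Py)+d(z,y)\big).$$
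Then $H_{aj}$ is $\ell_{aj}$-Lipschitz and lies within $r^2$ of $x_a\circ P$ on $P^{-1}B_j$. Likewise $\rho_j$ is $1$-Lipschitz and lies within $r^2$ of $d_g(p_j,P\,\cdot)$. The functions $\lambda_j=(2r-\rho_j)_+/\sum_k(2r-\rho_k)_+$ form a $C/r$-Lipschitz partition of unity with bounded overlap.

Set $H_a=\sum_j\lambda_jH_{aj}$. Then $|H_a-x_a\circ P|\leq r^2$, and
\begin{align*}
H_a(z)-H_a(z')={}&\sum_j\lambda_j(z)\big(H_{aj}(z)-H_{aj}(z')\big)\\
&+\sum_j\big(\lambda_j(z)-\lambda_j(z')\big)\big(H_{aj}(z')-x_a(Pz')\big).
\end{align*}
If $d(z,z')\leq r/2$, then $Pz,Pz'\in B_j$ for each $j$ that contributes. Hence
$$|H_a(z)-H_a(z')|\leq\big(|dx_a|(Pz)+Cr\big)d(z,z').$$
Composing $(H_a)$ with the nearest point projection gives a Lipschitz map $F:Z\to M$ within $Cr^2$ of $P$. On any Riemannian manifold inside $Z$ it satisfies $|dF|^2\leq m+Cr$.

In case (a) take $Z=U_i=M_i$, $r^2=\epsilon_i$ and $\chi_i=1$. Then $F_i$ is homotopic to $P$, so it has nonzero degree. Its Jacobian is at most $(|dF_i|^2/m)^{m/2}\leq1+o(1)$ in absolute value. So the degree is $\pm1$, and we orient $M$ to make it $1$.

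In case (b) fix $r$. Let $Z$ be the open $r^2/2$-neighborhood of $M$ in the common space, and let $P$ be a nearest point map. Let $\chi$ be a Lipschitz cutoff which equals $1$ near $M$ and vanishes outside the $r^2/4$-neighborhood. Since $F|_M$ is homotopic to the identity, $\int_{M_i}\chi F^*dV_g\to V$. Since $\Vol(M_i)\leq V$, lower semicontinuity gives $\Vol(M_i\cap\{\chi<1\})\to0$. Thus $\|d\chi\|_{L^2(M_i)}\to0$. Now let $r\to0$ slowly.
\end{proof}

For a form $\alpha$ on $M_i$ let $[\alpha]=(F_i)_*(\chi_i\alpha)$, a current on $M$. If $\alpha$ is Lipschitz, then $d[\alpha]-[d\alpha]=(F_i)_*(d\chi_i\wedge\alpha)$ has mass at most $o(1)\|\alpha\|$.

By (\ref{Fi}) and the arithmetic-geometric mean inequality, $\Vol(M_i)\to V$. For the same reason, outside a set of volume $o(1)$ we have $\chi_i=1-o(1)$, and $dF_i$ is $o(1)$-close to an orientation preserving isometry. The image of the exceptional set also has volume $o(1)$. Off this image the function $[1]$ equals $1-o(1)$ times the number of preimages. On the other hand $[1]\to1$ in $L^1$, by the Poincar\'e inequality on $M$.

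We thus obtain sets $E_i\subset M$ and $E_i'=F_i^{-1}(E_i)$, with complements of volume $o(1)$, such that $E_i'$ avoids the exceptional set and $F_i:E_i'\to E_i$ is bijective. For a tensor $\alpha$ on $M_i$, let $\hat\alpha$ be its transport to $E_i$ by $dF_i$, extended by zero. For forms, the Cauchy-Schwarz inequality gives
\begin{equation}\label{mass}
\mathbf M([\alpha]-\hat\alpha)\leq o(1)\|\alpha\|,
\end{equation}
where $\mathbf M$ denotes mass.

We say that $\alpha_i\to\alpha$ \emph{in measure}, or \emph{weakly}, if $\hat\alpha_i\to\alpha$ in measure, or weakly in $L^2(M)$. We say that $\alpha_i\to\alpha$ \emph{in $L^p$} if $\hat\alpha_i\to\alpha$ in $L^p(M)$ and also $\int_{M_i\setminus E_i'}|\alpha_i|^p\to0$. For example, $\chi_iF_i^*\beta\to\beta$ in $L^2$ for every smooth form $\beta$. The usual rules apply to a weakly convergent sequence with $\|\alpha_i\|$ bounded. Its inner products with an $L^2$ convergent sequence converge, and $\|\alpha\|\leq\liminf\|\alpha_i\|$. If $\|\alpha_i\|\to\|\alpha\|$, it converges in $L^2$.

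\begin{lem}\label{rellich}
Let $\alpha_i$ be Lipschitz forms on $M_i$ with $\|\alpha_i\|+\|d\alpha_i\|\leq C$. Along a subsequence, $\alpha_i\to\alpha$ and $d\alpha_i\to d\alpha$ weakly. If the $\alpha_i$ are functions, then also $\alpha_i\to\alpha$ in measure.
\end{lem}
\begin{proof}
The first claim follows from (\ref{mass}) and $\mathbf M(d[\alpha_i]-[d\alpha_i])\to0$. For functions, $[\alpha_i]$ is bounded in $BV(M)$ and hence precompact in $L^1$. Apply (\ref{mass}) again.
\end{proof}

\begin{lem}\label{Jlimit}
There is a K\"ahler structure $(\omega,J,g)$ on $M$, with the given metric $g$, such that $\omega_i\to\omega$ and $J_i\to J$ in measure.
\end{lem}
\begin{proof}
The forms $\omega_i$ and $*\omega_i$ are closed and bounded. By (\ref{mass}), $d\hat\omega_i=de_1+e_2$ and $d^*\hat\omega_i=d^*e_3+e_4$, where $\mathbf M(e_j)=o(1)$. Let $\mathcal H$ be the harmonic projection and $\mathcal G$ the Green operator of $(M,g)$. Then
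$$\hat\omega_i-\mathcal H\hat\omega_i=\mathcal G(d^*de_1+d^*e_2+dd^*e_3+de_4).$$
The operators acting on the $e_j$ are pseudodifferential of order at most zero, so they are of weak type $(1,1)$. They commute with the heat semigroup, which for times $s\leq1$ is uniformly bounded from measures to $L^1$. Applying the semigroup and letting $s\to0$, we find that $\hat\omega_i-\mathcal H\hat\omega_i\to0$ in measure. So $\omega_i$ converges in measure to a harmonic form $\omega$, and $J_i$ converges to the corresponding smooth orthogonal almost complex structure $J$.

To see that $J$ is integrable, take $u\in C^\infty(M)$ and solve
$$u_i-\Delta u_i=\chi_i\cdot(u-\Delta u)\circ F_i$$
on $M_i$. Then $u_i\in C^2$, and $u_i$ and $\Delta u_i$ are uniformly bounded by the maximum principle. So $\|du_i\|$ is bounded. Testing with $\chi_i\cdot\zeta\circ F_i$, for smooth $\zeta$, shows that the limit $u_\infty$ given by Lemma \ref{rellich} satisfies $(1-\Delta)(u_\infty-u)=0$. Hence $u_\infty=u$. Since $M_i$ is K\"ahler, $dJ_idu_i$ has type $(1,1)$ and $\|dJ_idu_i\|\leq C\|\Delta u_i\|$. By Lemma \ref{rellich} its weak limit is $dJdu$, which therefore has type $(1,1)$. Thus $\bar\p^2u=0$ for all $u$, and $J$ is integrable.
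\end{proof}

From now on $M$ carries this complex structure. Since $Ric(g)=g$, it is Fano and $\omega\in2\pi c_1(M)$.

\section{A smoothing lemma for the K\"ahler-Ricci flow}
The next lemma is the core of the paper. We first use it, and prove it in the rest of the section.

\begin{lem}\label{compact}
There are diffeomorphisms $\Psi_i:M\to M_i$ such that $\Psi_i^*J_i\to J$ smoothly and, with respect to these complex structures,
$$\Psi_i^*\omega_i=\theta_i+\ddb\varphi_i.$$
Here the $\theta_i$ are K\"ahler forms converging smoothly to $\omega$, $\sup\varphi_i=0$, and $e^{-q\varphi_i}\to1$ in $L^1$ for every $q>0$.
\end{lem}

\begin{lem}\label{smoothing}
Let $g_i(t)$ be the flow (\ref{KRF}) starting from $g_i$. Then $\Psi_i^*g_i(t)\to g$ smoothly on compact subsets of $M\times(0,\infty)$.
\end{lem}
\begin{proof}
We use a barrier of the kind found in \cite{GZ} and \cite{DL}. Write $Ric(\theta_i)-\theta_i=\ddb h_i$, with $h_i\to0$ smoothly. The flow is $\theta_i+\ddb\varphi$, where
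\begin{equation}\label{potential}
\dot\varphi=\log\frac{(\theta_i+\ddb\varphi)^n}{\theta_i^n}+\varphi-h_i,\qquad\varphi(0)=\varphi_i.
\end{equation}
The maximum principle gives $\varphi(t)\leq e^t\sup|h_i|$.

For a lower bound, fix $q\geq2$ and use Yau's theorem \cite{Y} to solve
$$(\theta_i+\ddb u)^n=c_ie^{-(q+1)\varphi_i}\theta_i^n,\qquad\sup u=0.$$
By Lemma \ref{compact}, $c_i\to1$ and the density tends to $1$ in $L^{n+1}$. Yau's Moser iteration bounds $u$ in terms of this norm and the Sobolev and Poincar\'e constants of $\theta_i$. So $u\geq-C_0$ for $i\geq i(q)$, where $C_0$ does not depend on $q$. Let $A=2(C_0+n+1)$ and
$$\underline\varphi=(1-qt)\varphi_i+tu+n(t\log t-t)-At,\qquad0\leq t\leq1/q.$$
Then $\theta_i+\ddb\underline\varphi\geq t(\theta_i+\ddb u)$ and $\underline\varphi\geq\varphi_i-C_0-n-A/2$. For large $i$, the right side of (\ref{potential}) evaluated at $\underline\varphi$ is therefore at least
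$$n\log t-q\varphi_i-A\geq\p_t\underline\varphi.$$
By comparison, $\varphi(1/q)\geq-Cq^{-1}\log q$. The maximum principle then gives $\varphi(t)\geq-e^t(Cq^{-1}\log q+\sup|h_i|)$ for $t\geq1/q$. Letting $i\to\infty$ and then $q\to\infty$, we see that $\varphi\to0$ uniformly on compact subsets of $M\times(0,\infty)$.

Finally, a bound for $|\varphi|$ on $M\times[a,b]$ bounds all derivatives of $\varphi$ on $M\times[a',b]$ for $a'>a$ (\cite{ST}, \cite{GZ}). These estimates come from the maximum principle and interior parabolic regularity. They depend on the background K\"ahler structure only through smooth bounds, so they are uniform in $i$. Hence $\varphi\to0$ smoothly.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{compact}.}
Let $L_i$ and $L$ be the anti-canonical bundles, with Hermitian metrics of curvature $\omega_i$ and $\omega$. As the volumes converge, the integer $L_i^n$ equals $v:=L^n$ for large $i$. Fano manifolds of dimension $n$ form a bounded family \cite{KMM}. So we may assume that the polynomial $p'(k)=h^0(M_i,L_i^k)$ is independent of $i$, and that $L_i^k$ and $L^k$ are very ample for all $k\geq k_0$. By the Riemann-Roch and Kodaira vanishing theorems, both $p'(k)$ and $p(k)=h^0(M,L^k)$ have the form
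\begin{equation}\label{RR}
\frac v{n!}\Big(k^n+\frac n2k^{n-1}\Big)+O(k^{n-2}).
\end{equation}

\medskip\noindent\emph{Step 1. A weak limit of the embeddings.}
Fix $k\geq k_0$. Let $s_i=(s_{i,0},\dots,s_{i,N})$ be a basis of $H^0(M_i,L_i^k)$, and $\Phi_i:M_i\to\PP^N$ the associated embedding. Let $\pi_i(x)$ be the orthogonal projection of $\C^{N+1}$ onto the line $\Phi_i(x)$. By Bourguignon-Li-Yau \cite{BLY}, we can choose the basis so that $\int\pi_i\,\omega_i^n$ is a multiple of the identity. Put
$$w_i=\log|s_i|^2,\qquad\eta_i=\Phi_i^*\omega_{FS}=k\omega_i+\ddb w_i.$$
We have $(1-\pi_i)\bar\p\pi_i=0$, and $|d\pi_i|^2$ is a fixed multiple of $\tr_{\omega_i}\eta_i$. Thus $\|d\pi_i\|^2=c_nkv$ for a dimensional constant $c_n$.

By Lemmas \ref{rellich} and \ref{Jlimit}, $\pi_i$ converges in measure to a rank one orthogonal projection $\pi\in W^{1,2}$ with $(1-\pi)\bar\p\pi=0$. The regularity theorem of Uhlenbeck-Yau (\cite{UY}, \cite{Pop}) says that such a projection defines a coherent subsheaf, which is a subbundle off an analytic set of codimension at least two. Its double dual is a line bundle $D_k^{-1}$. So $\pi$ is the projection onto $\sigma=(\sigma_0,\dots,\sigma_N)$, where the $\sigma_a\in H^0(M,D_k)$ have no common divisor.

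The Fubini-Study form $\eta$ of the rational map $\Phi=[\sigma]$ is an $L^1$ form representing $2\pi c_1(D_k)$. Hence $\|d\pi\|^2=c_nD_k\cdot L^{n-1}$. Also $\int\pi\,\omega^n$ is a multiple of the identity, so the $\sigma_a$ are linearly independent. Therefore
\begin{equation}\label{Dk}
h^0(M,D_k)\geq p'(k),\qquad D_k\cdot L^{n-1}\leq kv.
\end{equation}
By a diagonal argument we do this for all $k\geq k_0$ at once.

\medskip\noindent\emph{Step 2. No energy is lost when $k$ is large.}
We write divisor classes additively. We use that the volume function $\vol$ is continuous on $N^1(M)_\R$, and that $\vol^{1/n}$ is concave on the big cone \cite[Theorems 2.2.44 and 11.4.9]{Laz}.

The classes $D_k/k$ are effective and of bounded degree, so they form a bounded set. Let $\alpha$ be a limit point. Take a rational class $\alpha'$ with $\alpha'-\alpha$ ample, and integers $k'=k+O(1)$ with $k'\alpha'$ integral. For large $k$ in the subsequence, $k'\alpha'-D_k$ is ample and has positive Euler characteristic. It is therefore effective, by Kodaira vanishing. So $h^0(k'\alpha')\geq p'(k)$ and $\vol(\alpha')\geq v$. Letting $\alpha'\to\alpha$ gives $\vol(\alpha)\geq v$.

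Put $E=\alpha-L$. By concavity, $(L+tE)^n=\vol(L+tE)\geq v$ for small $t>0$. By (\ref{Dk}), $E\cdot L^{n-1}\leq0$. It follows that $E\cdot L^{n-1}=0$ and, if $n\geq2$, that $E^2\cdot L^{n-2}\geq0$. The Hodge index theorem gives $E=0$. Thus $D_k/k\to L$, and $D_k$ is ample for large $k$.

Write $D_k\cdot L^{n-1}=d_kv$. The Khovanskii-Teissier inequalities \cite[\S1.6]{Laz} give $D_k^j\cdot L^{n-j}\leq d_k^jv$. Hence
$$h^0(D_k)=\chi(D_k)\leq\frac v{n!}\Big(d_k^n+\frac n2d_k^{n-1}\Big)+O(k^{n-2}).$$
If $d_k<k$, then $d_k\leq k-1/v$ because $d_kv$ is an integer. For large $k$ this contradicts (\ref{RR}) and (\ref{Dk}). So $d_k=k$ for all $k\geq k_1$. For these $k$ we have $\|d\pi_i\|=\|d\pi\|$. Since $\eta_i$ is quadratic in $d\pi_i$,
\begin{equation}\label{strong}
d\pi_i\to d\pi\ \text{ in }L^2,\qquad\eta_i\to\eta\ \text{ in }L^1.
\end{equation}

\medskip\noindent\emph{Step 3. The norms converge, and $p'(k)\leq p(k)$.}
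Fix $k\geq k_1$. Give $D_k$ a metric with harmonic curvature form, and put $w=\log|\sigma|^2$. The trace of this curvature is the constant $kn$. So $\Delta w=\rho:=2(\tr_\omega\eta-kn)$, and $\Delta w_i\to\rho$ in $L^1$ by (\ref{strong}).

On a log resolution of the base ideal of $\sigma$, the form $\eta$ is smooth and $w$ has logarithmic poles. Hence $\rho w\in L^1$. The identity $\|d\max(w,-b)\|^2=-\int\rho\max(w,-b)$ then shows that $w\in W^{1,2}$. Put
$$\tilde w_i=\chi_i\cdot\log(e^w+b_i^{-1})\circ F_i,$$
where $b_i\to\infty$ so slowly that $d\tilde w_i\to dw$ in $L^2$. Note that $\tilde w_i\leq C$, and $\tilde w_i\to w$ in measure.

Multiply $s_i$ by a constant so that $w_i-\tilde w_i$ has median zero. Let $z_i$ be the truncation of $w_i-\tilde w_i$ at the levels $\pm1$. Then
$$\|dz_i\|^2=-\int z_i\Delta w_i-\int\langle d\tilde w_i,dz_i\rangle.$$
So $\|dz_i\|$ is bounded, and Lemma \ref{rellich} gives a limit $z\in W^{1,2}\cap L^\infty$. The right side tends to $-\int z\rho-\int\langle dw,dz\rangle=0$. Thus $\|dz_i\|\to0$ and $z$ is constant. By the choice of median, $z=0$.

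Consequently $w_i\to w$ in measure. The cutoff functions $\psi_i=\chi_i(1-|z_i|)$ tend to $1$ in measure and satisfy
\begin{equation}\label{psi}
\|d\psi_i\|\to0,\qquad\psi_i\,dw_i\to dw\ \text{ in }L^2,\qquad w_i\leq C\ \text{ on }\operatorname{supp}\psi_i.
\end{equation}
For a smooth closed $(m-2)$-form $\beta$ on $M$, integration by parts gives
$$\Big|\int\psi_i^2\,(\eta_i-k\omega_i)\wedge F_i^*\beta\Big|\leq C\|d\psi_i\|\,\|\psi_i\,dw_i\|\to0.$$
By (\ref{strong}), $\eta$ and $k\omega$ are cohomologous. A line bundle on a Fano manifold is determined by its real Chern class. So $D_k=L^k$, and we may identify their Hermitian metrics. In particular $p'(k)\leq p(k)$.

\medskip\noindent\emph{Step 4. We have $p'(k-1)\geq p(k-1)$.}
We view sections of $L^{k-1}$ as $L^k$-valued $(n,0)$-forms. We need a version of H\"ormander's estimate which does not differentiate the decomposition into types; compare \cite{Do4}. Let $\tau'$ be any $L_i^k$-valued $n$-form with $\tau'$ and $d^\nabla\tau'$ in $L^2$. We claim that
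\begin{equation}\label{hormander}
\operatorname{dist}_{L^2}\big((\tau')^{n,0},H^0(K_{M_i}\otimes L_i^k)\big)\leq\|(d^\nabla\tau')^{n,1}\|+\|(\tau')^{n-1,1}\|.
\end{equation}
Indeed, for a smooth $\bar\p$-closed $L_i^k$-valued $(n,1)$-form $\alpha$, the Bochner-Kodaira-Nakano identity reads $\|\bar\p^*\alpha\|^2=\|\p^*\alpha\|^2+k\|\alpha\|^2$. Also
$$\langle(\tau')^{n,0},\bar\p^*\alpha\rangle=\langle(d^\nabla\tau')^{n,1},\alpha\rangle-\langle(\tau')^{n-1,1},\p^*\alpha\rangle.$$
The forms $\bar\p^*\alpha$ are dense in the orthogonal complement of the holomorphic forms. This proves (\ref{hormander}).

A divisor has zero capacity. So there is a smooth function $\zeta$ on $M$ which vanishes near $\{\sigma_0=0\}$ and has $\|1-\zeta\|+\|d\zeta\|$ as small as we please. Given $\tau\in H^0(K_M\otimes L^k)$, put $\Omega=\tau/\sigma_0$ and
$$\tau_i=\psi_i\,F_i^*(\zeta\Omega)\otimes s_{i,0}.$$
On the support of $\psi_i$, the function $|s_{i,0}|^2=e^{w_i}(\pi_i)_{00}$ is uniformly bounded. It tends to $|\sigma_0|^2$ in measure. The components of $F_i^*(\zeta\Omega)$ of type other than $(n,0)$ are bounded, and tend to zero in measure by Lemma \ref{Jlimit}. Hence $\|\tau_i-\tau_i^{n,0}\|\to0$ and $\|\tau_i\|\to\|\zeta\tau\|$. Next,
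$$d^\nabla\tau_i=d\psi_i\wedge F_i^*(\zeta\Omega)\otimes s_{i,0}+\psi_iF_i^*(d\zeta\wedge\Omega)\otimes s_{i,0}+\psi_i\nabla s_{i,0}\wedge F_i^*(\zeta\Omega).$$
The first term tends to zero in $L^2$. The norm of the second tends to $\|d\zeta\wedge\tau\|$.

For the third term we use $\nabla s_i=(\p w_i+\p\pi_i)s_i$. By (\ref{strong}) and (\ref{psi}), the functions $\psi_i^2|\nabla s_{i,0}|^2$ are uniformly integrable. Since $\nabla s_{i,0}$ has type $(1,0)$, the $(n,1)$-part of the third term involves only the $(n-1,1)$-part of $F_i^*(\zeta\Omega)$. So it tends to zero in $L^2$.

By (\ref{hormander}), the holomorphic projection of $\tau_i^{n,0}$ has norm at least
$$\|\zeta\tau\|-\|d\zeta\wedge\tau\|-o(1)\|\tau\|.$$
The error is uniform, since $\tau$ ranges over a finite dimensional space. For suitable $\zeta$ and large $i$ we obtain a linear injection of $H^0(M,L^{k-1})$ into $H^0(M_i,L_i^{k-1})$.

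\medskip\noindent\emph{Step 5. Conclusion.}
Steps 3 and 4 hold for all $k\geq k_1$, so $p'=p$. Fix one such $k$. Then $\sigma$ is a basis of $H^0(M,L^k)$, $\Phi$ is an embedding, and $w$ is smooth.

Let $Y$ be a limit of the $\Phi_i(M_i)$ in the Hilbert scheme. Since $\Phi_i\to\Phi$ in measure, $Y$ contains $\Phi(M)$. The two have the same Hilbert polynomial, so $Y=\Phi(M)$ as schemes. A proper flat family is smooth near a smooth fiber. Hence $\Phi_i(M_i)\to\Phi(M)$ smoothly as submanifolds, and there are diffeomorphisms $\Psi_i$ with $\Phi_i\circ\Psi_i\to\Phi$ smoothly. In particular $\Psi_i^*J_i\to J$. Using the complex structure $\Psi_i^*J_i$, put
$$\theta_i=\tfrac1k(\Psi_i^*\eta_i-\ddb w),\qquad\varphi_i=\tfrac1k(w-w_i\circ\Psi_i).$$
Then $\theta_i\to\omega$ smoothly and $\Psi_i^*\omega_i=\theta_i+\ddb\varphi_i$.

Choose $E_i''\subset E_i'$, with complement of volume $o(1)$, on which $\pi_i-\pi\circ F_i$, $w_i-w\circ F_i$ and $\eta_i-F_i^*\eta$ tend to zero uniformly. On $E_i''$ the maps $\Psi_i^{-1}$ and $F_i$ are $o(1)$-close. So $\varphi_i\to0$ uniformly on $\Psi_i^{-1}(E_i'')$. Moreover
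$$\int_{E_i''}\eta_i^n\to\int_M\eta^n=\int_{M_i}\eta_i^n.$$
Since $\Psi_i^*\eta_i\to\eta>0$ smoothly, the complement of $\Psi_i^{-1}(E_i'')$ has $g$-volume $o(1)$. Thus $\varphi_i\to0$ in measure on $M$.

Linear projections in $\PP^N$ give holomorphic charts for $\Psi_i^*J_i$ which converge smoothly. In these charts $\varphi_i+C|z|^2$ is plurisubharmonic. By Green's formula $\varphi_i-\sup\varphi_i$ is bounded in $L^1$, so $\sup\varphi_i$ is bounded. Compactness of plurisubharmonic functions and Hartogs' lemma now give $\varphi_i\to0$ in $L^1$ and $\sup\varphi_i\to0$. We subtract $\sup\varphi_i$ from $\varphi_i$. Finally, by Demailly-Koll\'ar \cite[Theorem 0.2]{DK}, if plurisubharmonic functions $u_i$ converge in $L^1_{loc}$ to a bounded $u$, then $e^{-qu_i}\to e^{-qu}$ in $L^1_{loc}$ for all $q>0$. This gives the last assertion. \hfill$\square$

\section{A stability lemma with the sharp rate}
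Fix a K\"ahler-Einstein structure $(\omega,J,g)$ on $M$. All K\"ahler forms in this section lie in $2\pi c_1$. The Ricci potential $h$ of $\omega'$ is defined by $Ric(\omega')-\omega'=\ddb h$ and $\int h\,\omega'^n=0$. We denote by $\D u$ the $J'$-anti-invariant part of $\Hess u$. Perelman's entropy is
$$\mu(g')=\inf\Big\{\int\big[\tfrac12(|df|^2+R)+f\big]e^{-f}dV_{g'}:\int e^{-f}dV_{g'}=1\Big\}.$$
We recall from \cite[Section 2 and Lemma 3.4]{SW} that $\mu(g)=n+\log V$. For $g'$ near $g$ the minimizer $f$ is unique, depends smoothly on $g'$, and satisfies
\begin{equation}\label{EL}
\Delta f-\tfrac12|df|^2+f+\tfrac12R=\mu(g').
\end{equation}
Put $\nabla\mu=g'-Ric(g')-\Hess f$. Along the flow, $\frac d{dt}\mu=\frac12\int|\nabla\mu|^2e^{-f}$. We prove the following inequality at the end of the section.

\begin{lem}\label{loj}
For $l$ large, every K\"ahler structure $(\omega',J',g')$ in a $C^l$ neighborhood of $(\omega,J,g)$ satisfies
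$$0\leq\mu(g)-\mu(g')\leq C\|\nabla\mu\|^{4/3},\qquad\|dh\|^{3/2}\leq C\|\D h\|\leq C'\|\nabla\mu\|.$$
\end{lem}

\begin{lem}\label{stability}
For $l$ large and $\delta$ small there are $\delta_1>0$ and $C$ with the following property. If a K\"ahler-Ricci flow $(\omega(t),J',g(t))$ on $M$ is $\delta_1$-close to $(\omega,J,g)$ in $C^l$ for $t\in[\frac12,1]$, then there are diffeomorphisms $f_t$ and a K\"ahler-Einstein structure with $f_t^*\omega(t)=\omega_\infty$, $\|f_t^*g(t)-g\|_{C^l}\leq\delta$ and (\ref{rate}). Moreover $\int_1^\infty\|\D h\|\,dt<\infty$.
\end{lem}
\begin{proof}
We follow the scheme of \cite[Lemma 3.2]{SW}, with parabolic smoothing in place of interpolation. Let $f_t$ be generated by $\frac12\nabla h$, with $f_1=\mathrm{id}$. Then $f_t^*\omega(t)$ is constant, and $\tilde g(t)=f_t^*g(t)$ satisfies $\p_t\tilde g=f_t^*\D h$. These two tensors determine $f_t^*J'$.

Suppose that $\|\tilde g(t)-g\|_{C^l}\leq\delta$ on $[1,T]$. Shi's estimates bound all derivatives of the curvature on $[\frac34,T]$. Since $\p_th=\frac12\Delta h+h+c(t)$, the tensor $B=\Hess h$ solves $\p_tB=\frac12\Delta_LB+B$. The Lichnerowicz Laplacian $\Delta_L$ preserves types, so $B=\D h$ solves the same equation. For both tensors, linear parabolic estimates give
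\begin{equation}\label{parabolic}
\|B(t)\|_{C^j(g(t))}\leq C_j\|B(t-\tfrac14)\|,\qquad1\leq t\leq T.
\end{equation}

Put $e(t)=\mu(g)-\mu(g(t))$. By Lemma \ref{loj},
$$-\dot e\geq c\|\nabla\mu\|^2\geq c'e^{3/4}\|\nabla\mu\|\geq c''e^{3/2}.$$
Hence $e(t)\leq C(t-\frac12)^{-2}$ and $\int_t^T\|\D h\|\leq C\int_t^T\|\nabla\mu\|\leq Ce(t)^{1/4}$. With (\ref{parabolic}) this gives
$$\int_t^T\|\p_s\tilde g\|_{C^l}\,ds\leq C\,e(t-\tfrac14)^{1/4}\leq C\min\{e(\tfrac12)^{1/4},t^{-1/2}\}.$$
If $\delta_1$ is small, then $\|\tilde g(T)-g\|_{C^l}\leq\delta/2$. So these estimates hold for all $T$, and (\ref{rate}) follows. The limit is smooth because (\ref{parabolic}) holds for every $j$. It is K\"ahler-Einstein because $\|dh\|^{3/2}\leq C\|\D h\|$ is integrable in $t$.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{loj}.}
As in Neeman's inequality \cite{Ne}, we reduce to the action of a torus.

\medskip\noindent\emph{Step 1. A gauge.}
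By Moser's lemma we may take $\omega'=\omega$. The compatible almost complex structures are $J_A=Je^A$, with $A$ symmetric and $AJ=-JA$. For a function $u$ with Hamiltonian field $X_u$, let $Q_Au$ be the variation of $A$ that corresponds to the Lie derivative $L_{X_u}J_A$. For small $A$,
\begin{equation}\label{QA}
\|Q_Au-Q_0u\|\leq C\|A\|_{C^1}\|u\|_{W^{2,2}}.
\end{equation}
If $J_A$ is integrable, $|Q_Au|$ is comparable to $|\D u|$.

Let $\mathfrak g$ be the kernel of $Q_0$ on functions of mean zero. It is the Lie algebra of the identity component $G$ of the group of holomorphic isometries. This compact group acts linearly on the tensors $A$, and $Q_A\xi=\xi\cdot A$ for $\xi\in\mathfrak g$.

By the slice theorem (see \cite{FS}), after applying a symplectomorphism we may assume that $J'=J_A$, where $Q_0^*A=0$ and $\kappa=\|A\|_{C^8}$ is as small as we wish. Since we can afford to lose derivatives, this is just the implicit function theorem on a Sobolev group of symplectomorphisms \cite{EM}, with $J'\in C^l$ as a parameter. The linearization is $Q_0^*Q_0$, which maps onto the image of $Q_0^*$.

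Write $h=\xi+h^\perp$, with $\xi\in\mathfrak g$ and $h^\perp\perp\mathfrak g$. Ellipticity gives $\|h^\perp\|_{W^{2,2}}\leq C\|Q_0h^\perp\|$. As $G$ preserves $\ker Q_0^*$, the tensors $\xi\cdot A$ and $Q_0h^\perp$ are orthogonal. So (\ref{QA}), applied to $h^\perp$, yields
\begin{equation}\label{split}
\|h^\perp\|_{W^{2,2}}+\|\xi\cdot A\|\leq C\|\D h\|.
\end{equation}

\medskip\noindent\emph{Step 2. Circle subgroups.}
Let $S(A)$ be the Hermitian scalar curvature of $J_A$ minus its mean. For our integrable structure $S=S(A)=\Delta h$. By Fujiki and Donaldson (\cite{Fu}, \cite{Do1}), $S$ is a moment map. This means that its derivative is a constant multiple of the adjoint of $u\mapsto J_AL_{X_u}J_A$. In particular $dS_0(B)=cQ_0^*(JB)$ with $c\neq0$, and for all small $A'$
\begin{equation}\label{moment}
\Big|\int u\,dS_{A'}(B)\Big|\leq C\|Q_{A'}u\|\,\|B\|.
\end{equation}

Suppose that $\eta\in\mathfrak g$ generates a circle, and let $\bar A$ be the average of $A$ over this circle. Then $\|A-\bar A\|\leq C_\eta\|\eta\cdot A\|$. On the segment from $0$ to $\bar A$ we have $\eta\cdot A'=0$. On the segment from $\bar A$ to $A$ we have $\|\eta\cdot A'\|\leq\|\eta\cdot A\|$. Integrating (\ref{moment}) along both segments gives
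$$\Big|\int S\eta\Big|\leq C_\eta\|\eta\cdot A\|^2.$$

The system $B\mapsto(\bar\p B,Q_0^*B,Q_0^*JB)$ has injective symbol. Indeed, view $B$ as a symmetric tensor of type $(0,2)$. The symbol of $\bar\p$ at a covector $\nu$ annihilates only multiples of $\nu^{0,1}\otimes\nu^{0,1}$, and the double divergence detects these. Let $\Pi$ be the projection onto the finite dimensional kernel $W$ of the system. Then
$$\|B\|_{W^{2,2}}\leq C\big(\|\bar\p B\|_{W^{1,2}}+\|Q_0^*B\|+\|dS_0(B)\|+\|\Pi B\|\big).$$
Take $B=\eta\cdot A$. Then $Q_0^*B=0$ and $dS_A(B)=X_\eta S$. Since $J_A$ is integrable, $B$ is annihilated by the linearized Nijenhuis operator at $A$. Replacing the operators at $A$ by those at $0$ costs $C\kappa\|B\|_{W^{2,2}}$, which we absorb. Hence $\|\eta\cdot A\|\leq C_\eta(\|\eta\cdot\Pi A\|+\|S\|_{W^{1,2}})$.

We also have $|\int S\eta|=|\int h\Delta\eta|\leq C_\eta\|h\|$. Since $\min(a,b+c)\leq\sqrt{ab}+c$, we conclude that
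\begin{equation}\label{circle}
\Big|\int S\eta\Big|\leq C_\eta\big(\|h\|^{1/2}\|\eta\cdot\Pi A\|+\|S\|_{W^{1,2}}^2\big).
\end{equation}

\medskip\noindent\emph{Step 3. The inequality for $h$.}
Acting by $G$, we may assume that $\xi$ lies in the Lie algebra $\mathfrak t$ of a fixed maximal torus. The weights of $W$ and the coordinate hyperplanes of a lattice basis cut $\mathfrak t$ into finitely many pointed rational cones. Fix lattice generators for each cone. Then $\xi=\sum c_j\eta_j$, where the $\eta_j$ generate one cone and $0\leq c_j\leq C\|h\|$. No weight changes sign on this cone, so
$$c_j\|\eta_j\cdot\Pi A\|\leq\|\xi\cdot\Pi A\|\leq\|\xi\cdot A\|.$$
By interpolation, $\|S\|_{W^{1,2}}^2\leq C\|h\|\,\|h\|_{W^{6,2}}\leq C\kappa\|h\|$. Now (\ref{split}) and (\ref{circle}) give
$$\|dh\|^2=-\int S\xi-\int h\Delta h^\perp\leq C\|h\|^{1/2}\|\D h\|+C\kappa\|h\|^2+C\|h\|\,\|\D h\|.$$
Since $\|h\|\leq C\|dh\|$ and $\kappa$ is small, $\|dh\|^{3/2}\leq C\|\D h\|$.

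\medskip\noindent\emph{Step 4. The inequality for $\mu$.}
The anti-invariant part of $-\nabla\mu$ is $\D f$, and its trace is $\Delta(f+h)$. So $\|d(f+h)\|_{W^{1,2}}\leq C\|\nabla\mu\|$, and hence $\|\D h\|\leq C\|\nabla\mu\|$. With Step 3 this gives $\|df\|\leq C\|\nabla\mu\|^{2/3}$.

A constant test function shows that $\mu(g')\leq\mu(g)$. The mean of $f$ is at least $\log V$, by Jensen's inequality. Integrating (\ref{EL}), we obtain
$$\mu(g)-\mu(g')\leq\frac1{2V}\|df\|^2\leq C\|\nabla\mu\|^{4/3}.\eqno\square$$

\section{Proof of the main theorems}
\noindent\textbf{Proof of Theorem \ref{main}.}
Fix $l$ and $\delta$. Suppose that the convergence statement fails for $\epsilon=1/i$ and $C=i$, with counterexamples $M_i$. By Lemmas \ref{Jlimit}, \ref{compact} and \ref{smoothing}, a subsequence of the flows, pulled back by $\Psi_i$, converges smoothly on $[\frac12,1]$ to a K\"ahler-Einstein structure $(\omega,J,g)$. Apply Lemma \ref{stability} at this structure, after increasing $l$ and decreasing $\delta$ if necessary. It gives the conclusion for all large $i$, with a constant independent of $i$. This is a contradiction.

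For the last assertion, suppose that some diffeomorphisms give convergence to a smooth K\"ahler-Einstein structure at the rate $t^{-\alpha}$ in $C^3$, with $\alpha>1/2$. We use the notation of Section 4, centered at this limit. By Moser's lemma, the structure at time $t$ is isomorphic to $(\omega_\infty,J_A)$ with $\|A\|_{C^1}=O(t^{-\alpha})$. We do not impose the slice condition.

Integrating (\ref{moment}) from $0$ to $A$ gives $|\int S\xi|\leq C\|A\|_{C^1}^2\|h\|$. From (\ref{QA}) we get $\|h^\perp\|_{W^{2,2}}\leq C\|\D h\|+C\|A\|_{C^1}\|h\|$. Inserting these bounds in $\|dh\|^2=-\int S\xi-\int h\Delta h^\perp$, we find for large $t$
$$\|h\|_{W^{2,2}}\leq C(\|h\|+\|\D h\|)\leq C'(t^{-2\alpha}+\|\D h\|).$$
The right side is integrable by Lemma \ref{stability}. By (\ref{parabolic}) with $B=\Hess h$, every $C^j$ norm of $\p_tg(t)$ is then integrable. So $g(t)$ converges smoothly, with no change of gauge, to a K\"ahler-Einstein metric on $(M',J')$. \hfill$\square$

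\bigskip
\noindent\textbf{Proof of Theorem \ref{GH}.}
The volumes agree because $c_1^2=8$ for both $\mathbb F_1$ and $\PP^1\times\PP^1$. The Futaki invariant of $M'$ is nonzero, so the Calabi energy has a positive lower bound on $2\pi c_1(M')$ \cite{Do2}. This rules out convergence to a K\"ahler-Einstein metric.

By Ferry-Okun \cite{FO}, every compact simply connected Riemannian manifold is a Gromov-Hausdorff limit of Riemannian metrics on $S^3$. So it is enough to approximate a given Riemannian $S^3$ by metrics in $2\pi c_1(M')$.

\medskip\noindent\emph{Step 1. A short map onto $S^3$.}
We can insert a long neck around any divisor $\{s=0\}$ without changing the K\"ahler class. Put $\ell=\log|s|^2$, for a smooth Hermitian metric. Let $\beta$ be convex and constant near $-\infty$, with $0\leq\beta'\leq5$ and with $\beta''\geq1/T$ on $[-5T,-T]$. For a K\"ahler form $\theta$ and a small $c>0$ independent of $T$,
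$$\theta+c\ddb\beta(\ell)\geq\tfrac12\theta+c\beta''(\ell)\sqrt{-1}\,\p\ell\wedge\bar\p\ell.$$
In the new metric $|d\ell|^2\leq CT$ wherever $-5T\leq\ell\leq-T$.

Take affine coordinates $(z,w)$ on $\C^2\subset\mathbb F_1$, a large $T$, and an integer $p>T$. The formulas
$$w=e^\zeta,\qquad z=e^{(\zeta+\nu)/p},\qquad\zeta\in[-2T,-T]+\sqrt{-1}\,[0,T],\quad|\nu|\leq1,$$
define a holomorphic chart, in which the curve $\{w=z^p\}$ is $\{\nu=0\}$. Insert a neck with parameter $T$ around the closure of $\{w=0\}$. Then $|d\zeta|^2\leq CT$ in the chart. Next insert a neck with parameter $T'\gg T$ around the closure of $\{w=z^p\}$.

On $\{-2T'\leq\log|\nu|\leq-T'\}$ the map $(\zeta/T,\log|\nu|/T')$ is a circle bundle over a unit cube, and its differential is as small as we please. Compose it with a fixed smooth map which takes an interior ball of the cube radially onto $S^3\setminus\{o\}$, and the rest of the cube to $o$. Extend by $o$ to $\mathbb F_1$, and pull back to the product $M'$. We obtain a metric $g'$ in $2\pi c_1(M')$ and a smooth surjection $u:M'\to S^3$ with arbitrarily small Lipschitz constant.

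All fibers of $u$ are connected, and $u$ is a product bundle over $S^3\setminus\{o\}$. Hence, for any $\epsilon>0$, any two points $x,x'$ are joined by a path whose image has length less than $d(ux,ux')+\epsilon$.

\medskip\noindent\emph{Step 2. Shortcuts.}
Choose such a path for each pair of points in a finite $\epsilon$-net of $(M',g')$. After a small perturbation, which may move the endpoints, the paths are disjoint embedded arcs. Along each arc $\gamma$ take tubular coordinates $(s,y)\in\R\times\R^{m-1}$, orthonormal on $\gamma$, with $\p_{y_1}=J'\p_s$ there.

Precompose $u$ with a smooth map, $C^0$ close to the identity, which retracts a very thin tube around each arc onto the arc. This multiplies the Lipschitz constant by a bounded factor. So we may assume that $u$ is $\frac12$-Lipschitz and depends only on $s$ near each arc.

Choose a smooth function $a(s)$ with $|\p_su|<a\leq1$, equal to $1$ near the ends of $\gamma$, and with $\int a\,ds<\operatorname{length}(u\circ\gamma)+\epsilon$. Let $\lambda(\rho)\in[0,1]$ be a logarithmic cutoff, equal to $1$ near $0$ and supported in $[0,r]$, with $\rho|\lambda'|+\rho^2|\lambda''|\leq r$. For each arc, subtract $\ddb\big((1-a^2)y_1^2\lambda(|y|)\big)$ from the K\"ahler form. Near $\gamma$ the result is
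$$g''=g'-(1-a^2)\lambda\,(ds^2+dy_1^2)+O(r).$$
For small $r$ this is a K\"ahler metric in the same class, and $g''\leq2g'$. In the tubes $g''\geq(a^2-O(r))g'$, so $u$ is $1$-Lipschitz for $g''$. Each arc now has length $\int a\,ds+O(r)$. Therefore
$$d(ux,ux')\leq d_{g''}(x,x')\leq d(ux,ux')+C\epsilon$$
for all $x,x'$, with an absolute constant $C$. So $u$ is a $C\epsilon$-Gromov-Hausdorff approximation. \hfill$\square$

\begin{rmk}
The constant $\epsilon$ in Theorem \ref{main} comes from a compactness argument and is not effective. The smoothness of $M$ is used throughout, and we make no claim about neighborhoods of singular K\"ahler-Einstein varieties.
\end{rmk}

\end{document}
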